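\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsfonts,mathrsfs}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\Id}{{\rm d}}
\newcommand{\Sd}{\underline{\rm d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\f}{\frac}
\newcommand{\eop}{\hfill$\blacksquare$\medskip}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{On the paramagnetic inequality for Schr\"odinger semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the paramagnetic conjecture of Hogreve, Schrader and Seiler (1978) for
homogeneous magnetic fields in two and three dimensions: such a field increases
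the partition function of a spin $1/2$ particle, in every electric potential and
at every temperature. Lieb had obtained the zero temperature case. The result is
deduced from a reverse diamagnetic inequality for Schr\"odinger semigroups on
arbitrary Riemannian manifolds, with constants that depend neither on the
geometry nor on the potential. Its main ingredient is a universal bound on the
stochastic area of Brownian loops, which we obtain by combining the Feynman-Kac
formula for an auxiliary nonabelian connection with Stahl's theorem. We also
determine all smooth planar fields that are paramagnetic at zero temperature for
every potential. It follows that the conjectured inequality is destroyed by every
nonzero smooth compactly supported perturbation of a homogeneous planar field.
\end{abstract}

\section{Setting and some notation}

Throughout, $M$ is a connected smooth Riemannian manifold without boundary. It
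need not be complete, so every domain in $\IR^m$ is allowed. We write $p_t(x,y)$
for the minimal heat kernel of $\Delta/2$. A function $v:M\to\IR$ is called
{\it admissible} if $v=v^{(1)}-v^{(2)}$, where
$0\leq v^{(1)}\in\mathsf{L}^1_{\rm loc}(M)$ and where $v^{(2)}\geq 0$ belongs to
the Kato class, that is,
\[
\lim_{t\searrow 0}\ \sup_{x\in M}\int_0^t\int_M p_s(x,y)v^{(2)}(y)\,
\mathrm{vol}(\Id y)\,\Id s=0 .
\]
For a smooth real one-form $\beta$ and an admissible $v$, consider
\[
q_{\beta,v}(u)=\f12\int_M|(\Id+\ii\beta)u|^2\,\Id\mathrm{vol}
+\int_M v|u|^2\,\Id\mathrm{vol},\qquad u\in\mathsf{C}^\infty_0(M).
\]
By theorem 2.6 in \cite{Gu}, this is the restriction of a closed semibounded form
which is given by the same expression. The closure of $q_{\beta,v}$ is denoted by
the same symbol, and $H_\beta(v)$ is the associated operator. On a Euclidean
domain this amounts to Dirichlet boundary conditions. Traces of nonnegative
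operators may take the value $+\infty$.

If $M\subset\IR^m$ with $m\in\{2,3\}$ and $\beta=\sum_j\beta_j\Id x_j$, we put
$D_\beta=\sum_{j=1}^m\sigma_j(-\ii\partial_j+\beta_j)$, where the $\sigma_j$ are
the Pauli matrices. The {\it Pauli operator} $P_\beta(v)$ is defined by closing
the form
\[
\f12\|D_\beta u\|^2+\int_M v|u|^2\,\Id x,\qquad u\in\mathsf{C}^\infty_0(M,\IC^2).
\]
This makes sense for admissible $v$ if $\Id\beta$ is bounded or $v$ is bounded
from below. We write $\mathscr{E}_\beta(v)$ for the bottom of the spectrum of
$P_\beta(v)$. After a rotation and a gauge transformation, a homogeneous magnetic
field of strength $b\in\IR$ on $\IR^m$ is given by
\[
\beta_b:=\f b2\,(x_1\Id x_2-x_2\Id x_1).
\]
Since $D_{\beta_b}^2=(\Id+\ii\beta_b)^*(\Id+\ii\beta_b)+b\sigma_3$, we have
\begin{align}
\Tr\e^{-tP_{\beta_b}(v)}=2\cosh(tb/2)\,\Tr\e^{-tH_{\beta_b}(v)}.\label{split}
\end{align}

Probability will be needed only when $M$ is compact and $v$ is smooth. Let then
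$\IP^x_t$ be the law of the Brownian bridge $\omega:[0,t]\to M$ from $x$ to $x$.
It is a continuous semimartingale on the closed interval $[0,t]$ (see chapter 5
of \cite{Hsu}). We denote Stratonovich differentials by $\Sd$, and define a
probability measure on loops by
\begin{align}
\IE^v_t[\Psi]:=\f{1}{\Tr\e^{-tH_0(v)}}\int_M p_t(x,x)
\int\Psi(\omega)\,\e^{-\int_0^tv(\omega_s)\Id s}\,\IP^x_t(\Id\omega)\,
\mathrm{vol}(\Id x).\label{loop}
\end{align}
For a smooth map $f=(f_1,\dots,f_n):M\to\IR^n$ we set
$|\Id f|^2=\sum_j|\Id f_j|^2$ and
\[
A_{jk}:=\f12\int_0^t(f_j\Id f_k-f_k\Id f_j)(\Sd\omega_s),\qquad
Q:=\int_0^t|\Id f|^2(\omega_s)\,\Id s .
\]
These are the stochastic areas and the quadratic variation of the loop
$f\circ\omega$.

\section{Main results}

Semigroup domination, as in \cite{Gu}, shows that a magnetic field can only lower
the partition function of a spinless particle. Our main result says that in a
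homogeneous field, the spin always outweighs this loss.

\begin{Theorem}\label{main}
Let $M$ be a domain in $\IR^2$ or $\IR^3$, possibly the whole space, and let $v$
be admissible. Then for all $b\in\IR$ and all $t>0$,
\[
\Tr\e^{-tP_{\beta_b}(v)}\ \geq\ \Tr\e^{-tP_0(v)} .
\]
The inequality is strict if $b\neq0$ and the right-hand side is finite.
\end{Theorem}

\begin{Remark}\label{hist}{\rm
1. Hogreve, Schrader and Seiler \cite{HSS} conjectured the {\it paramagnetic
inequality}
\begin{align}
\Tr\e^{-tP_\beta(v)}\geq\Tr\e^{-tP_0(v)}\label{hss}
\end{align}
for general fields and potentials, as a counterpart to the universal diamagnetism
of spinless particles \cite{Si}. Lieb proved its zero temperature limit
$\mathscr{E}_\beta(v)\leq\mathscr{E}_0(v)$ for homogeneous fields (see the
appendix of \cite{AHS}), and Avron and Seiler \cite{ASe} extended this to a class
of polynomial planar fields. Avron and Simon \cite{ASi} then disproved the
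general conjecture with an inhomogeneous field, using the Aharonov-Bohm effect.
Asymptotic versions and further counterexamples are due to Erd\H{o}s \cite{E1};
see also the survey \cite{E2}. To the best of our knowledge, the case of a
homogeneous field at a fixed positive temperature had remained open.

2. By integration in $t$, theorem \ref{main} gives
$\Tr\Psi(P_{\beta_b}(v))\geq\Tr\Psi(P_0(v))$ whenever $\Psi$ is the Laplace
transform of a positive measure on $(0,\infty)$. Negative powers of the shifted
operators are an example.}
\end{Remark}

In view of (\ref{split}), we need a {\it lower} bound on a spinless magnetic
partition function. We prove it on any manifold. Define
\[
\Phi(x):=\begin{cases}
1-x^2/3,&0\leq x<1,\\
1.85\,\e^{-x},&1\leq x<5/4,\\
2\,\e^{-x},&x\geq5/4.
\end{cases}
\]
By lemma \ref{char} a), one has $\Phi(x)>1/\cosh x$ for all $x>0$.

\begin{Theorem}\label{rev}
Let $M$ be arbitrary, let $v$ be admissible, and let $f:M\to\IR^2$ be smooth with
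$|\Id f|^2\leq2$. Put $\alpha:=(f_1\Id f_2-f_2\Id f_1)/2$. Then for all
$b\in\IR$ and $t>0$,
\begin{align}
\Tr\e^{-tH_{b\alpha}(v)}\ \geq\ \Phi(t|b|/2)\,\Tr\e^{-tH_0(v)}
\ \geq\ \f{\Tr\e^{-tH_0(v)}}{\cosh(tb/2)} .\label{revd}
\end{align}
\end{Theorem}

\begin{Remark}\label{plan}{\rm
1. For a free particle in a large Euclidean cube, the quotient of the two traces
approaches Landau's value $x/\sinh x$, where $x=t|b|/2$. So the exponential rate
in (\ref{revd}) is optimal, and theorem \ref{main} becomes false if the spin term
is multiplied by any number in $[0,1)$. For small $x$, comparing $1-x^2/3$ with
$x/\sinh x=1-x^2/6+O(x^4)$ shows that no potential can raise the diamagnetic
susceptibility at zero field above twice that of a free particle.

2. The proof runs as follows. The quotient of the traces, as a function
$\varphi$ of $x$, is the characteristic function of $2A_{12}/t$ under
(\ref{loop}). This is well known; Sinha and Samuel \cite{SS} used it to bound
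$\varphi$ from below in terms of the susceptibility. A trace version of Lieb's
argument shows that $\e^x\varphi(x)$ is nondecreasing (proposition \ref{lieb}).
By itself this yields only $\varphi(x)\geq\e^{-x}$, which is weaker than
$1/\cosh x$ at every $x>0$. The new ingredient is a bound on the second moment of
the area that is independent of $v$ (theorem \ref{area}). An elementary lemma on
characteristic functions then combines the two facts.}
\end{Remark}

The bound on the area reads:

\begin{Theorem}\label{area}
Let $M$ be compact, and let $v:M\to\IR$ and $f:M\to\IR^n$ be smooth. Then for
all $t>0$,
\begin{align}
\sum_{j<k}\IE^v_t\big[A_{jk}^2\big]\ \leq\
\f1{16}\IE^v_t\big[Q^2\big]-\f1{48}\big(\IE^v_t[Q]\big)^2.\label{ar}
\end{align}
In particular, the left-hand side is at most $n^2t^2/24$ if $|\Id f|^2\leq n$.
\end{Theorem}

For the free Brownian loop in $\IR^n$ the left-hand side equals $n(n-1)t^2/24$,
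so the bound exceeds the free value only by the factor $n/(n-1)$.

The proof uses the Bessis-Moussa-Villani conjecture \cite{BMV}, which was
established by Stahl:

\begin{Theorem}[Stahl \cite{St}]\label{stahl}
For Hermitian matrices $S_0,S_1$ of the same size there is a finite positive
measure $\mu$ on $\IR$ with compact support such that
\[
\Tr\e^{S_0-hS_1}=\int\e^{-hy}\,\mu(\Id y)\quad\text{ for all $h\in\IR$.}
\]
\end{Theorem}

Theorems 1 and 2 in \cite{St} state this for $S_1\geq0$ and $h\geq0$. The version
above follows by adding a scalar to $S_1$ and continuing analytically in $h$.

We apply theorem \ref{stahl} to a Schr\"odinger operator on an auxiliary vector
bundle, which has nothing to do with the physical spin. This operator is affine
in a parameter $h$, and the holonomy of its connection sees the areas at order
$h^2$. For $n=2$ and $M=\IR^2$ it is a Hamiltonian of Rashba type. Reading off
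iterated integrals from a unitary holonomy is a familiar device in rough path
theory \cite{CL}.\medskip

{\it Proof of theorem \ref{area}.} Write $\IE=\IE^v_t$. Choose Hermitian
$r\times r$ matrices $\gamma_1,\dots,\gamma_n$ with
$\gamma_j\gamma_k+\gamma_k\gamma_j=2\delta_{jk}$, and let $\tau$ be the matrix
trace divided by $r$. For $\eta\in\IR^n$ put
$\theta_\eta:=\sum_j\eta_j\gamma_j\,\Id f_j$, and define on
$\mathsf{L}^2(M,\IC^r)$
\[
K(\eta):=\f12(\Id+\ii\theta_\eta)^*(\Id+\ii\theta_\eta)
+v-\f12\sum_j\eta_j^2|\Id f_j|^2 .
\]
The anticommutation relations give
$|\theta_\eta u|^2=\sum_j\eta_j^2|\Id f_j|^2|u|^2$. Hence the form of $K(\eta)$,
whose domain is the Sobolev space $\mathsf{H}^1(M,\IC^r)$, equals
\begin{align}
\f12\|\Id u\|^2+\int_Mv|u|^2\,\Id\mathrm{vol}
+\mathrm{Re}\,\langle\Id u,\ii\theta_\eta u\rangle ,\label{affine}
\end{align}
which is affine in $\eta$. Let
\[
F(\eta):=\f{\Tr\e^{-tK(\eta)}}{r\Tr\e^{-tH_0(v)}},\qquad G(h):=F(h,\dots,h).
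\]
Then $G(0)=1$. Both functions are smooth, because the heat kernel of a smooth
family of Laplace type operators on a compact manifold depends smoothly on the
parameters (theorem 2.48 in \cite{BGV}). There are three steps.\medskip

I) {\it One has $G''(0)=\IE[Q]$.}\smallskip

Conjugation by the unitary matrix $\gamma_j$ fixes $\gamma_j$ and changes the
sign of every other $\gamma_k$. So $F$ is invariant under changing the signs of
all $\eta_k$ with $k\neq j$, and $\partial_j\partial_kF(0)=0$ for $j\neq k$. If
only $\eta_j$ is nonzero, the gauge transformation $\e^{\ii\eta_jf_j\gamma_j}$
turns $K(\eta)$ into $r$ copies of $H_0(v-\eta_j^2|\Id f_j|^2/2)$. By lemma
\ref{fk}, we then have
\[
F(\eta)=\IE\Big[\exp\Big(\f{\eta_j^2}2\int_0^t|\Id f_j|^2(\omega_s)\,\Id s\Big)\Big].
\]
Thus $G''(0)=\sum_j\partial_j^2F(0)=\IE[Q]$.\medskip

II) {\it One has $G''''(0)\geq G''(0)^2$.}\smallskip

Define $G_l$ like $G$, but with the form (\ref{affine}) restricted to the span of
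the first $l$ eigenfunctions of $K(0)$. The union of these spans is dense in
$\mathsf{H}^1(M,\IC^r)$, so $G_l\to G$ pointwise by lemma \ref{forms} a). Since
(\ref{affine}) is affine, theorem \ref{stahl} gives
$G_l(h)=\int\e^{-hy}\mu_l(\Id y)$ with $\mu_l\geq0$. Apply the Cauchy-Schwarz
inequality in $\mathsf{L}^2(\mu_l)$ to the functions $1$ and
$\e^{hy}-2+\e^{-hy}$, and let $l\to\infty$. The result is
\[
\big(G(h)-2+G(-h)\big)^2\leq G(2h)-4G(h)+6-4G(-h)+G(-2h).
\]
Now divide by $h^4$ and let $h\to0$.\medskip

III) {\it One has $48\sum_{j<k}\IE[A_{jk}^2]\leq3\,\IE[Q^2]-G''''(0)$.}\smallskip

Let $T^h$ be the parallel transport of $\Id+\ii h\sum_j\gamma_j\Id f_j$ along
$\omega$. It is unitary. Taking traces and real parts in lemma \ref{fk} gives
$G(h)=\IE[\e^{h^2Q/2}\,\mathrm{Re}\,\tau(T^h_t)]$. Therefore
\begin{align}
R(h):=\IE\big[\e^{h^2Q/2}\big]-G(h)
=\f12\,\IE\Big[\e^{h^2Q/2}\,\tau\big((T^h_t-1)^*(T^h_t-1)\big)\Big]\geq0 .\label{R}
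\end{align}
The function $R$ is smooth, as $Q$ is bounded, and $R(0)=R''(0)=0$ by I).
Nonnegativity then forces $R'(0)=R'''(0)=0$, so that
\[
\lim_{h\to0}h^{-4}R(h)=\f{3\,\IE[Q^2]-G''''(0)}{24}.
\]
On the other hand, lemma \ref{hol} states that
$h^{-2}(T^h_t-1)\to2\sum_{j<k}A_{jk}\gamma_j\gamma_k$ in probability. A product
of two or four distinct $\gamma_j$ has trace zero, since moving its first factor
to the end changes its sign. Hence the matrices $\gamma_j\gamma_k$, $j<k$, are
orthonormal for the scalar product $\tau(S^*S')$. Fatou's lemma, applied in
(\ref{R}), gives
\[
\lim_{h\to0}h^{-4}R(h)\geq2\sum_{j<k}\IE[A_{jk}^2],
\]
which proves III).\medskip

The three steps together give (\ref{ar}). If $|\Id f|^2\leq n$, then
$0\leq Q\leq nt$. With $s=\IE[Q]$, the right-hand side of (\ref{ar}) is then at
most $nts/16-s^2/48$. This expression increases on $[0,nt]$ and equals
$n^2t^2/24$ at $s=nt$.\eop

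The second ingredient rests on Lieb's idea of multiplying a trial function by
states of the lowest Landau level (appendix of \cite{AHS}). We apply it to a whole
eigenbasis and to two arbitrary field strengths.

\begin{Proposition}\label{lieb}
In the situation of theorem \ref{rev}, let $M$ be compact and $v$ smooth. Then
for all $b,\delta\in\IR$,
\[
\Tr\e^{-tH_{(b+\delta)\alpha}(v)}\geq\e^{-t|\delta|/2}\,\Tr\e^{-tH_{b\alpha}(v)} .
\]
\end{Proposition}

{\it Proof.} Put $\zeta:=\sqrt{|\delta|/2}\,(f_1-\ii\,\mathrm{sgn}(\delta)f_2)$
and $U_k:=\e^{-|\zeta|^2/2}\zeta^k/\sqrt{k!}$ for $k\geq0$, with $U_{-1}:=0$.
Then $\sum_k|U_k|^2=1$. From
$\ii\delta\alpha=(\zeta\,\Id\bar\zeta-\bar\zeta\,\Id\zeta)/2$ we get
\[
(\Id+\ii\delta\alpha)U_k=\big(\sqrt k\,U_{k-1}-\bar\zeta\,U_k\big)\,\Id\zeta .
\]
Using $\sqrt k\,U_k=\zeta U_{k-1}$, it follows that
\[
\sum_k\overline{U_k}\,(\Id+\ii\delta\alpha)U_k=0,\qquad
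\sum_k|(\Id+\ii\delta\alpha)U_k|^2=|\Id\zeta|^2\leq|\delta| .
\]
By the product rule, every smooth $u$ therefore satisfies
\begin{align}
\sum_kq_{(b+\delta)\alpha,v}(U_ku)\leq q_{b\alpha,v}(u)+\f{|\delta|}2\|u\|^2.\label{ims}
\end{align}
Let $(u_j)$ and $(u_l')$ be orthonormal eigenbases of $H_{b\alpha}(v)$ and
$H_{(b+\delta)\alpha}(v)$, with eigenvalues $\lambda_j$ and $\lambda_l'$. The
numbers $\pi_{jl}:=\sum_k|\langle u_l',U_ku_j\rangle|^2$ satisfy
$\sum_l\pi_{jl}=\sum_j\pi_{jl}=1$, and (\ref{ims}) for $u=u_j$ says that
$\sum_l\pi_{jl}\lambda_l'\leq\lambda_j+|\delta|/2$. By Jensen's inequality,
\[
\e^{-t|\delta|/2}\e^{-t\lambda_j}\leq\sum_l\pi_{jl}\,\e^{-t\lambda_l'} .
\]
Summing over $j$ proves the claim.\eop

{\it Proof of theorem \ref{rev}.} Only the first inequality in (\ref{revd})
remains to be shown. We treat three cases of increasing generality.\medskip

I) {\it $M$ is compact and $v$ is smooth.}\smallskip

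Let $X:=2A_{12}/t$ and $\varphi(x):=\IE^v_t[\cos(xX)]$. By lemma \ref{fk},
\[
\Tr\e^{-tH_{b\alpha}(v)}=\varphi(t|b|/2)\,\Tr\e^{-tH_0(v)}.
\]
Theorem \ref{area} with $n=2$ gives $\IE^v_t[X^2]\leq2/3$, and proposition
\ref{lieb} shows that $\e^x\varphi(x)$ is nondecreasing. Hence $\varphi\geq\Phi$
by lemma \ref{char} b).\medskip

II) {\it $M$ is compact and $v$ is bounded.}\smallskip

Choose uniformly bounded smooth $v_l$ that converge to $v$ in every
$\mathsf{L}^p(M)$, $p<\infty$. By the Sobolev inequality,
$|\int(v_l-v)|u|^2|\leq\epsilon_l\|u\|^2_{\mathsf{H}^1}$ with $\epsilon_l\to0$.
So every eigenvalue converges, by the min-max principle. Both traces converge by
dominated convergence, and I) carries over.\medskip

III) {\it The general case.}\smallskip

Let $M_1\subset M_2\subset\dots$ exhaust $M$ by relatively compact domains with
smooth boundary. If $M$ is compact, take $M_k=M$, and $N=M$ below. For
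$c\in\{0,b\}$, let $q^k_c$ be the form given by the expression for
$q_{c\alpha,v}$, with $v^{(2)}$ replaced by $\min(v^{(2)},k)$, on the domain
\[
\mathsf{H}^1_0(M_k)\cap\mathsf{L}^2(M_k,v^{(1)}\Id\mathrm{vol}).
\]
With $Z_t$ as in appendix \ref{apD}, we claim that
\begin{align}
Z_t(q^k_b)\geq\Phi(t|b|/2)\,Z_t(q^k_0).\label{loc}
\end{align}
By doubling a slightly larger smooth domain, we find a compact manifold $N$
without boundary that contains a neighbourhood $O$ of $\overline{M_k}$, together
with a metric and a smooth map $f:N\to\IR^2$ that agree on $O$ with the given
ones. Multiply this metric by a smooth function which is at least $1$, equals $1$
near $\overline{M_k}$, and is sufficiently large outside a compact subset of $O$.
Then $|\Id f|^2\leq2$ on all of $N$. Now apply II) on $N$ to the bounded
potentials
\[
l\,1_{N\setminus M_k}+1_{M_k}\big(\min(v^{(1)},l)-\min(v^{(2)},k)\big),
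\qquad l=1,2,\dots
\]
The corresponding forms increase to $q^k_c$ as $l\to\infty$, because
$\mathsf{H}^1_0(M_k)$ consists of the elements of $\mathsf{H}^1(N)$ that vanish
almost everywhere outside $M_k$. So lemma \ref{forms} b) yields (\ref{loc}).

The domain of $q^k_c$ is contained in that of $q_{c\alpha,v}$. Indeed, one first
approximates $u$ by its bounded truncations $u\min(1,l/|u|)$, and then mollifies
in finitely many charts. Both approximations converge in $\mathsf{H}^1$ and in
$\mathsf{L}^2(v^{(1)}\Id\mathrm{vol})$, with supports in a fixed compact subset
of $M$. Moreover $q^k_c\geq q_{c\alpha,v}$, and
$q^k_c(u)\to q_{c\alpha,v}(u)$ for all $u\in\mathsf{C}^\infty_0(M)$. By lemma
\ref{forms} a), we may let $k\to\infty$ in (\ref{loc}).\eop

{\it Proof of theorem \ref{main}.} Apply theorem \ref{rev} with
$f(x)=(x_1,x_2)$, so that $b\alpha=\beta_b$. Then use (\ref{split}) and lemma
\ref{char} a).\eop

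We now ask how far the field may deviate from a homogeneous one. In the plane and
at zero temperature there is a complete answer, which is proved in appendix
\ref{apB}.

\begin{Theorem}\label{class}
Let $\beta$ be a smooth real one-form on $\IR^2=\IC$, and write
$\Id\beta=B\,\Id x_1\wedge\Id x_2$. The following are equivalent.
\begin{itemize}
\item[\rm i)] $\mathscr{E}_\beta(v)\leq\mathscr{E}_0(v)$ for every
$v\in\mathsf{L}^1_{\rm loc}(\IR^2)$ that is bounded from below.
\item[\rm ii)] $\mathscr{E}_\beta(v)\leq\mathscr{E}_0(v)$ for every
$v=|x|^2+w$ with a real $w\in\mathsf{L}^\infty(\IR^2)$.
\item[\rm iii)] There are entire functions $h_1,h_2,\dots$ without a common zero,
for which $N:=\sum_j|h_j|^2$ converges locally uniformly, such that
\[
B=\tfrac12\Delta\log N\qquad\text{or}\qquad B=-\tfrac12\Delta\log N .
\]
\end{itemize}
In this case $B$ is real analytic and does not change sign.
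\end{Theorem}

The choice $N=\e^{|b||z|^2/2}$ gives Lieb's theorem in the plane. The implication
from iii) to i) is the zero mode argument of Lieb and of Avron and Seiler
\cite{ASe}. The content of theorem \ref{class} is that no other field has this
property.

\begin{Corollary}\label{rigid}
Let $B$ be a smooth bounded field on $\IR^2$ that is constant on some nonempty
open set. Then (\ref{hss}) holds for all admissible $v$ and all $t>0$ if and only
if $B$ is constant on $\IR^2$.
\end{Corollary}

{\it Proof.} If $B$ is constant, this is theorem \ref{main}. Otherwise $B$ is not
real analytic, so $\mathscr{E}_\beta(v)>\mathscr{E}_0(v)$ for some $v=|x|^2+w$
with $w$ bounded. Both traces in (\ref{hss}) are finite for all $t>0$, by the
diamagnetic inequality and the boundedness of $B$. As $t\to\infty$ they are
governed by the ground state energies, so (\ref{hss}) fails for large $t$.\eop

\begin{Remark}{\rm
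Two questions are not settled here. We do not know whether $\Phi(x)$ can be
replaced in (\ref{revd}) by $x/\sinh x$, which would be best possible. Nor do we
know whether the inhomogeneous fields in theorem \ref{class} iii) satisfy
(\ref{hss}) at positive temperature.}
\end{Remark}

\appendix

\section{Two auxiliary results on Brownian loops}

In this section $M$ is compact. Let $\theta$ be a smooth one-form with values in
the Hermitian $r\times r$ matrices. The parallel transport of $\Id+\ii\theta$
along $\omega$ is the unitary process defined by
\[
\Id T_s=-\ii\,\theta(\Sd\omega_s)\,T_s,\qquad T_0=1 .
\]
The following pinned Feynman-Kac formula is standard. We include its derivation
from the formula in \cite{Gu}.

\begin{Lemma}\label{fk}
Let $w:M\to\IR$ be smooth and $K=(\Id+\ii\theta)^*(\Id+\ii\theta)/2+w$. Then
\[
\e^{-tK}(x,x)=p_t(x,x)\int\e^{-\int_0^tw(\omega_s)\Id s}\,T_t^{-1}\,
\IP^x_t(\Id\omega).
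\]
\end{Lemma}

{\it Proof.} Up to a time $s<t$, the measure $\IP^x_t$ has the density
$p_{t-s}(\omega_s,x)/p_t(x,x)$ with respect to Brownian motion started at $x$.
For smooth data on a compact manifold, the Feynman-Kac formula holds at every
point (theorem 2.11 and the last corollary of section 2 in \cite{Gu}). It gives
\[
p_t(x,x)\int\e^{-\int_0^sw(\omega_u)\Id u}\,T_s^{-1}\,\IP^x_t(\Id\omega)
=\int_M\e^{-sK}(x,y)\,p_{t-s}(y,x)\,\mathrm{vol}(\Id y).
\]
Let $s\nearrow t$. Use bounded convergence on the left, and the joint continuity
of the kernel of $\e^{-sK}$ on the right.\eop

\begin{Lemma}\label{hol}
Let $T^h$ be the parallel transport for $\theta=h\sum_j\gamma_j\Id f_j$, with
$\gamma_j$ as in the proof of theorem \ref{area}. Then
\[
h^{-2}(T^h_t-1)\longrightarrow2\sum_{j<k}A_{jk}\gamma_j\gamma_k\quad\text{ as $h\to0$}
\]
in probability under every $\IP^x_t$, and hence under the measure (\ref{loop}).
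\end{Lemma}

{\it Proof.} Put $Y^j_s=f_j(\omega_s)-f_j(x)$, $\Gamma_s=\sum_j\gamma_jY^j_s$ and
$Q_s=\int_0^s|\Id f|^2(\omega_u)\Id u$. Since
$\sum_{j,k}\gamma_j\gamma_k[Y^j,Y^k]_s=Q_s$, the It\^o form of the equation for
$T^h$ is
\[
T^h_s=1-\ii h\int_0^s\Id\Gamma\,T^h-\f{h^2}2\int_0^sT^h\,\Id Q .
\]
Limits of processes will be taken uniformly on $[0,t]$ in probability; stochastic
integration is continuous for this convergence. As $T^h$ is unitary,
$hT^h\to0$, and the equation shows that $T^h\to1$. It then shows that
$(T^h-1)/h\to-\ii\Gamma$. Because the loop is closed, $\Gamma_t=0$, and so
\begin{align*}
\f{T^h_t-1}{h^2}&=-\ii\int_0^t\Id\Gamma\,\f{T^h-1}h-\f12\int_0^tT^h\,\Id Q\\
&\longrightarrow-\int_0^t\Id\Gamma\,\Gamma-\f{Q_t}2
=-\sum_{j,k}\gamma_j\gamma_k\int_0^tY^k\,\Sd Y^j .
\end{align*}
Finally, $Y_0=Y_t=0$ implies $\int_0^tY^k\,\Sd Y^j=-A_{jk}$.\eop

\section{Proof of theorem \ref{class}}\label{apB}

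Let $\psi$ be any smooth real solution of $\Delta\psi=B$. After a gauge
transformation, $\beta=-\partial_2\psi\,\Id x_1+\partial_1\psi\,\Id x_2$. For a
spinor $u=(u^+,u^-)$ we then have
\begin{align}
D_\beta u=-2\ii\,\big(\e^{-\psi}\partial_z(\e^{\psi}u^-),\
\e^{\psi}\partial_{\bar z}(\e^{-\psi}u^+)\big).\label{dbar}
\end{align}
A function $N$ as in iii) is the restriction to $z'=\bar z$ of the entire
function $\sum_jh_j(z)\overline{h_j(\overline{z'})}$, and $\log N$ is
subharmonic. This proves the last assertion of the theorem. Clearly i) implies
ii).\medskip

{\it iii) implies i).} Take $\psi=\pm\f12\log N$, according to the sign in iii).
Put $\xi_j=(0,\e^{-\psi}\overline{h_j})$ in the first case and
$\xi_j=(\e^\psi h_j,0)$ in the second. Then $D_\beta\xi_j=0$ and
$\sum_j|\xi_j|^2=1$. For real $\chi\in\mathsf{C}^\infty_0(\IR^2)$ we have
$|D_\beta(\chi\xi_j)|=|\Id\chi||\xi_j|$. Using every $\chi\xi_j$ as a trial
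function and summing over $j$ gives
$\mathscr{E}_\beta(v)\|\chi\|^2\leq q_{0,v}(\chi)$, which is i).\medskip

{\it ii) implies iii).} We begin with a convex duality argument, of the kind used
in density functional theory \cite{Li}. Let
$\mathscr{C}\subset\mathsf{L}^1(\IR^2,\IR)\times\IR$ be the convex cone of all
pairs $(\rho,a)$ for which there are finitely many
$u_j\in\mathsf{C}^\infty_0(\IR^2,\IC^2)$ with
\[
\rho=\sum_j|u_j|^2,\qquad a\geq\f12\sum_j\|D_\beta u_j\|^2+\int|x|^2\rho\,\Id x .
\]
For real $\chi\in\mathsf{C}^\infty_0(\IR^2)$, the pair
$(\chi^2,q_{0,|x|^2}(\chi))$ lies in the closure of $\mathscr{C}$. Otherwise the
Hahn-Banach theorem gives $w\in\mathsf{L}^\infty$ and $c\in\IR$ such that
$\int w\rho+ca$ is nonnegative on $\mathscr{C}$ and negative at this pair.
Necessarily $c\geq0$. Since $a\geq0$ on $\mathscr{C}$, we may increase $c$
slightly, and then normalize to $c=1$. But this means
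$\mathscr{E}_\beta(|x|^2+w)\geq0>\mathscr{E}_0(|x|^2+w)$, contrary to ii).

By Fatou's lemma, applied to $\int|x|^2\rho$, there are thus finite families
$(u_j)$ with $\sum_j|u_j|^2$ arbitrarily close to $\chi^2$ in $\mathsf{L}^1$ and
with $\sum_j\|D_\beta u_j\|^2\leq\|\Id\chi\|^2+\epsilon$, for any $\epsilon>0$.
In the plane, logarithmic cut-off functions provide $\chi_k$ that equal $1$ on
the disc of radius $k$ and satisfy $\|\Id\chi_k\|\to0$. We obtain finite families
$(u_{k,j})_j$ such that, as $k\to\infty$,
\[
\sum_j|u_{k,j}|^2\to1\ \text{ in $\mathsf{L}^1_{\rm loc}$},\qquad
\sum_j\|D_\beta u_{k,j}\|^2\to0 .
\]

Consider the $\ell^2$-valued functions $g^+_k=(\e^{-\psi}u^+_{k,j})_j$ and
$g^-_k=(\e^{\psi}\overline{u^-_{k,j}})_j$. They are bounded in
$\mathsf{L}^2_{\rm loc}$, and $\partial_{\bar z}g^\pm_k\to0$ in
$\mathsf{L}^2_{\rm loc}$ by (\ref{dbar}). Fix a disc $O$ centred at $0$, and
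subtract from $g^\pm_k$ the convolution of $1_O\,\partial_{\bar z}g_k^\pm$ with
$1/(\pi z)$. This produces holomorphic functions $h^\pm_k:O\to\ell^2$ with
$g^\pm_k-h^\pm_k\to0$ in $\mathsf{L}^2(O,\ell^2)$. The functions
\[
L^\pm_k(z,z'):=\sum_jh^\pm_{k,j}(z)\,\overline{h^\pm_{k,j}(\overline{z'})}
\]
are holomorphic and locally uniformly bounded on $O\times O$. By Montel's theorem
and a diagonal argument, we may assume that they converge locally uniformly for
every disc of integer radius. On the set $z'=\bar z$, each limit equals the
$\mathsf{L}^1_{\rm loc}$ limit of $|g_k^\pm|^2$. A holomorphic function is
determined by its values on this set, so the limits fit together to entire
functions $L^\pm$ on $\IC^2$.

The kernels $L^\pm(z,\overline{z'})$ are positive semidefinite. Their reproducing
kernel Hilbert spaces are separable and consist of entire functions. Choosing
orthonormal bases $(e^\pm_j)$, possibly empty, we get
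\[
N_\pm(z):=L^\pm(z,\bar z)=\sum_j|e^\pm_j(z)|^2 ,
\]
with locally uniform convergence by Dini's theorem. By construction,
\[
\e^{2\psi}N_++\e^{-2\psi}N_-=1 .
\]
It follows that $\sum_{j,l}|e^+_je^-_l|^2=N_+N_-\leq1/4$. By Liouville's theorem
each $e^+_je^-_l$ is constant, and hence so is $N_+N_-$. The continuous functions
$\e^{2\psi}N_+$ and $\e^{-2\psi}N_-$ thus have a constant sum and a constant
product, so both are constant. At least one of them is positive. Applying
$\Delta\log$ to it gives $B=-\f12\Delta\log N_+$ or $B=\f12\Delta\log N_-$.\eop

\section{Some inequalities for characteristic functions}

\begin{Lemma}\label{char}
{\rm a)} One has $\Phi(x)\cosh x>1$ for all $x>0$.\smallskip

{\rm b)} Let $X$ be a real random variable with $\IE[X^2]\leq2/3$, and let
$\varphi(x)=\IE[\cos(xX)]$. If $\e^x\varphi(x)$ is nondecreasing on $[0,\infty)$,
then $\varphi\geq\Phi$ on $[0,\infty)$.
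\end{Lemma}

{\it Proof.} a) For $0<x<1$,
\[
\Phi(x)\cosh x\geq(1-x^2/3)(1+x^2/2)=1+x^2(1-x^2)/6>1 .
\]
For $1\leq x<5/4$ the product is at least
$0.925\,(1+\e^{-5/2})>0.925\cdot1.082>1$. For $x\geq5/4$ it equals
$1+\e^{-2x}$.\smallskip

b) The power series of $\arcsin^2$ shows that on $[0,2]$,
\[
g(w):=\f{\arccos^2(1-w)}{w}=\sum_{k\geq1}\f{2^{k+1}w^{k-1}}{k^2\binom{2k}k}
=2+\f w3+\dots
\]
In particular $g$ is increasing and convex, and $g(1)=\pi^2/4$. Fix $x>0$ and put
$W=1-\cos(xX)$ and $a=\IE[W]=1-\varphi(x)$. Since $Wg(W)\leq x^2X^2$,
\begin{align}
\IE[Wg(W)]\leq2x^2/3 .\label{wg}
\end{align}
From $g(w)\geq2+w/3$ and $\IE[W^2]\geq a^2$ we get $2a+a^2/3\leq2x^2/3$. Hence
$\varphi(x)\geq1-x^2/3$, which is the claim on $[0,1)$. At $x=1$ the same
inequality gives $a\leq\sqrt{11}-3$, so that
$\e\,\varphi(1)\geq\e\,(4-\sqrt{11})>1.85$. By monotonicity, this proves the
claim on $[1,5/4)$.

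For the remaining range we show that
\begin{align}
\varphi(x)\geq\min\Big\{\f1{2-\e^{-x}},\ 1-\f{8x^2}{3\pi^2}\Big\}.\label{dich}
\end{align}
Suppose $\varphi(x)<1/(2-\e^{-x})$. Since $\varphi(2x)\geq\e^{-x}\varphi(x)$,
\[
\IE[W^2-W]=\f{1+\varphi(2x)}2-\varphi(x)\geq\f{1-(2-\e^{-x})\varphi(x)}2>0 .
\]
By convexity, $Wg(W)\geq g(1)W+g'(1)(W^2-W)$, where $g'(1)>0$. So (\ref{wg})
yields $\pi^2a/4\leq2x^2/3$, and (\ref{dich}) follows.

At $x=5/4$ we have $0.286<\e^{-x}<0.287$. The two numbers in (\ref{dich}) then
exceed $0.583$ and $0.577$ respectively, while $2\e^{-x}<0.574$. Thus
$\e^x\varphi(x)\geq2$ at $x=5/4$, and by monotonicity for all $x\geq5/4$.\eop

\section{Some facts on quadratic forms}\label{apD}

Let $q$ be a closed semibounded form in a separable Hilbert space, not
necessarily densely defined. Its min-max values are
\[
\mu_j(q):=\inf_{S\subset\mathsf{D}(q),\ \dim S=j}\ \ \max_{u\in S,\ \|u\|=1}q(u),
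\]
with $\inf\emptyset=\infty$. The infimum may be restricted to subspaces of a form
core. We put $Z_t(q):=\sum_j\e^{-t\mu_j(q)}$. This is the trace of the semigroup
that $q$ generates on the closure of $\mathsf{D}(q)$; both quantities are
infinite if there is essential spectrum. The following two facts are standard.

\begin{Lemma}\label{forms}
Let $q$ and $q_1,q_2,\dots$ be closed semibounded forms.\smallskip

{\rm a)} Assume $\mathsf{D}(q_l)\subset\mathsf{D}(q)$ and $q_l\geq q$ for all
$l$. Assume also that every $u$ in some core of $q$ lies in $\mathsf{D}(q_l)$ for
large $l$ and satisfies $q_l(u)\to q(u)$. Then $Z_t(q_l)\to Z_t(q)$.\smallskip

{\rm b)} Extend all forms by $+\infty$ outside their domains. If $q_l\nearrow q$
pointwise and $Z_t(q_1)<\infty$, then $Z_t(q_l)\to Z_t(q)$.
\end{Lemma}

{\it Proof.} a) We have $\mu_j(q_l)\geq\mu_j(q)$. Testing with finite dimensional
subspaces of the core gives $\mu_j(q_l)\to\mu_j(q)$. Now use Fatou's lemma.\smallskip

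b) Let $\mu=\lim_l\mu_j(q_l)\leq\mu_j(q)$, and suppose $\mu<\infty$. The first
$j$ orthonormal eigenvectors of $q_l$ are bounded in the form norm of $q_1$,
whose domain is compactly embedded. Along a subsequence they converge to an
orthonormal family. Let $u$ be a unit vector in its span. By lower
semicontinuity, $q_k(u)\leq\mu$ for each $k$, so $q(u)\leq\mu$. Hence
$\mu_j(q)=\mu$, and dominated convergence gives the claim.\eop

\end{document}
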